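\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title[Uniform time controllability for wave maps]{Exact controllability in uniform time \\ for wave maps with arbitrary target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove large data controllability, in a time independent of the data, for wave maps in any space dimension $d\ge2$ into any complete Riemannian manifold. On the unit ball with boundary control, blow-up is the only obstruction: given two smooth solutions on $[0,T]$, the initial state of one can be steered exactly to the final state of the other if $T>4$, and approximately in $C^\infty$ in the sharp range $T>2$. For the energy critical equation on the flat two-torus, with a control near the boundary of a fundamental square and a compact target without harmonic spheres, two smooth states can be joined in a fixed time if and only if they are homotopic. In these geometries this answers questions of Coron, Krieger and Xiang, who treated the circle in a time depending on the energy. The proof uses high frequency waves to produce a curvature force inside a thin null layer. By the holonomy theorem, this force acts in every direction in which the equation is not linear.
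\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the control of large solutions $u(t,x):[0,T]\times B\to N$ of the wave map equation
\begin{equation}\label{WM}
 \W(u):=\na_t\p_tu-\sum_{j=1}^d\na_j\p_ju=0 \quad\text{in } Q:=[0,T]\times B.
\end{equation}
Here $B$ is the closed unit ball of $\R^d$ with $d\ge2$, $N$ is a smooth, complete and connected Riemannian manifold of dimension $n$, and $\na$ is its Levi-Civita connection pulled back by $u$. The state at time $t$ is
\[
 u[t]:=(u(t),\p_tu(t)):B\to TN.
\]
The control is the trace of $u$ on $[0,T]\times\p B$. So to steer one state to another in time $T$ is to find a solution of \eqref{WM} having these states at $t=0$ and $t=T$. We work with states and solutions which are smooth up to the boundary.

For large data, nonlinear wave equations are usually controlled by damping the solution until it is close to an equilibrium, and then applying a local result; see Dehman--Lebeau--Zuazua \cite{DLZ} and Joly--Laurent \cite{JL}. The resulting time depends on the size of the data, and \cite{DLZ} raised the problem of making it uniform. For local results on equations with derivative nonlinearities, and for control between equilibria, see \cite{Yao,Zhang}.

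The control theory of wave maps has been developed for maps defined on the circle. Krieger--Xiang \cite{KX} treated spherical targets below the energy of a great circle, and Coron--Krieger--Xiang \cite{CKX1} removed the energy restriction. In \cite{CKX2} the same three authors showed, for compact orientable targets, that any two homotopic states can be joined in a time depending on their energies, and that the time is uniform for steady states. Among the open problems in \cite[Section 1.1]{CKX2} are the extension to higher dimensions, uniform or optimal control times for general states, and boundary control.

\subsection{Boundary control}
For $d\ge2$ smooth wave maps may blow up; see for instance \cite{KST}. A singularity which forms inside the domain of dependence of $B$ is beyond the reach of any control. More generally, if two states can be joined in time $T$, then the first is the initial state of \emph{some} smooth solution in $Q$, and the second is the final state of \emph{some} smooth solution in $Q$. Our main results say that nothing more is needed.

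\begin{thm}[approximate case]\label{thm:app}
Let $d\ge2$, let $N$ be any complete connected Riemannian manifold, and let $T>2$. For any two smooth solutions $v_0,v_1$ of \eqref{WM} there are smooth solutions $u_j$ of \eqref{WM} such that
\[
 u_j[0]=v_0[0],\qquad u_j[T]\to v_1[T]\quad\text{in }C^\infty(B).
\]
\end{thm}

\begin{thm}[exact case]\label{thm:ex}
If moreover $T>4$, there is a smooth solution $u$ of \eqref{WM} with $u[0]=v_0[0]$ and $u[T]=v_1[T]$.
\end{thm}

The times are independent of the states, the target and the dimension. By scaling they become $2\varrho$ and $4\varrho$ on a ball of radius $\varrho$. Theorem \ref{thm:app} fails for $T\le2$, even for two different constant maps, because the point $(T/2,0)$ then lies in the domains of dependence of both ends of $Q$.

\subsection{The energy critical equation}
In dimension two, the solutions $v_0,v_1$ are supplied by a theorem of Sterbenz--Tataru \cite[Corollary 1.4]{ST}: {\it Let $N$ be compact, and suppose that}
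\begin{equation}\label{nosph}
 \text{\it every harmonic map $\R^2\to N$ of finite energy is constant.}
\end{equation}
{\it Then all smooth data on $\R^2$, with values in $N$ or in a Riemannian covering of $N$, generate global smooth wave maps.} Condition \eqref{nosph} holds for instance if $N$ has nonpositive sectional curvature. For such targets we obtain an unconditional statement, which also covers internal control on $\T^2=\R^2/\mathbb Z^2$.

\begin{thm}\label{thm:2d}
Let $d=2$, and let $N$ be a compact connected Riemannian manifold satisfying \eqref{nosph}.
\begin{enumerate}
\item If $T>4$, any two smooth states on $B$ are joined by a smooth solution of \eqref{WM}.
\item Let $\mathcal O\subset\T^2$ be an open set containing the boundary of the square $[-\frac12,\frac12]^2$, and let $T\ge2\sqrt2$. Two smooth states on $\T^2$ are joined by a smooth map $u:[0,T]\times\T^2\to N$, with $\W(u)$ supported in $[0,T]\times\mathcal O$, if and only if their underlying maps $\T^2\to N$ are homotopic.
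\end{enumerate}
\end{thm}

For a compact target which violates \eqref{nosph}, such as $\mathbb S^2$, the same corollary of \cite{ST} gives global regularity below the least energy of a nonconstant harmonic map. Theorem \ref{thm:ex} then applies to the restrictions to $B$ of all such smooth data.

To our knowledge these are the first large data controllability results for wave maps in more than one space dimension. In contrast with \cite{KX,CKX1,CKX2}, the proof involves no damping. We pass from $v_0$ to $v_1$ across a single null hyperplane, in three steps.
\begin{enumerate}
\item A wave of amplitude $h$ and frequency $h^{-2}$, travelling along a null vector $L$, exerts in the limit $h\to0$ the force $R(\om)Lu$. Here $R$ is the curvature of $N$, and $\om$ is a bivector, parallel along the rays, which we may choose freely.
\item In a thin null layer, crossed by the rays at a small angle, the equation with this force reduces to a control system for curves in $N$. The reduced system can be run for as long as we like at an arbitrarily small cost in real time.
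\item The reduced system is controllable in all directions moved by the holonomy group. The other directions form a Euclidean factor of the universal cover, where the equation is linear.
\end{enumerate}

Several of the tools are borrowed. Fast oscillations were used to enlarge the set of available forces by Agrachev--Sarychev \cite{AS}. Large amplitude expansions like the one in the first step belong to the transparent geometric optics of Joly--M\'etivier--Rauch \cite{JMR}, and the force has the form of the Mathisson--Papapetrou force on a spinning particle. The layer is related to the short pulses of Christodoulou \cite{Chr}, applied to wave maps in \cite{WY}, and to characteristic gluing for the Einstein equations \cite{ACR}, where Czimek--Rodnianski \cite{CR} use high frequency waves to remove obstructions. In the third step we linearize along excursions which come back to their starting point, as in Coron's return method \cite{Cor}.

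The method has limits. It gives no bound on the cost of the control, it is restricted to smooth states, and it does not treat general control regions satisfying the geometric condition of \cite{BLR}. We also do not know whether Theorem \ref{thm:ex} holds for $2<T\le4$.

Our conventions are $R(X,Y)=[\na_X,\na_Y]-\na_{[X,Y]}$ and $R(X\wedge Y)=R(X,Y)$. Greek indices are raised with the signature $(+,-,\dots,-)$, so that $\Box=\p^\al\p_\al=\p_t^2-\Delta$. Norms of maps into $N$ refer to a fixed isometric embedding in a Euclidean space.

\section{Proof in the approximate case: Theorem \ref{thm:app}}
We first show that a curvature force may be added to the equation. We then reduce the theorem to a control problem in one space dimension, and finally solve that problem. Most of the construction takes place in the truncated cone
\[
 \CC:=\{0\le t\le T,\ t+|x|\le T+2\}\supset Q.
\]

\subsection{Preliminary reductions}\label{ss:prel}
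Since $Q$ is simply connected, we may lift $v_0,v_1$ to the universal cover of $N$. By de Rham's theorem \cite[Chapter IV]{KN}, this cover is a Riemannian product $\R^k\times N'$, where $N'$ has no nonzero parallel vector field. The equation splits accordingly. The $\R^k$ component solves the linear wave equation, which is exactly controllable between smooth states for $T>2$. (A proof, independent of this section, is contained in Lemma \ref{lem:loc}.) So in this section we assume that
\begin{equation}\label{noflat}
 \text{$N$ is simply connected and has no nonzero parallel vector field.}
\end{equation}
We shall use the following standard facts.

\smallskip
\noindent{\it Extension.} A smooth map $v$ from a compact convex subset of $\R^{1+d}$ to $N$ extends to a convex neighborhood. Compose this extension with $X\mapsto X_0+\chi(X)(X-X_0)$, where $X_0$ is in the set and $\chi$ is a cut-off. The result is an extension to $\R^{1+d}$ which is constant outside any prescribed neighborhood of the set. In the same way $v^*TN$ gets an orthonormal frame $e_1,\dots,e_n$ which is constant there.

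\smallskip
\noindent{\it Forces.} A force is a smooth family of vectors $F(t,x,q)\in T_qN$. By tangential projection, every section of $v^*TN$ has the form $F(t,x,v)$, where $F(t,x,\cdot)=0$ at all points at which the section vanishes. We abbreviate $F(t,x,u)$ to $F(u)$.

\smallskip
\noindent{\it Normal coordinates.} Given a smooth map $v$ and a frame, put $\Phi(t,x,Z)=\exp_{v(t,x)}(Z^ie_i)$ for small $Z\in\R^n$. For $u=\Phi(t,x,Z(t,x))$, the equation $\W(u)=F(u)$ becomes
\begin{equation}\label{PZ}
 \PP(Z):=\Box Z+\Gamma(Z)(\p^\al Z,\p_\al Z)+2A_\al(Z)\p^\al Z+V(Z)=0.
\end{equation}
The coefficients are smooth in $(t,x,Z)$, the bilinear map $\Gamma(Z)$ is symmetric, and
\begin{equation}\label{coef}
\begin{gathered}
 \Gamma(0)=0,\qquad \p_\al+A_\al(0)=\na_\al,\qquad V(0)=\W(v)-F(v),\\
 (\p_XA_\al)(0)Y-(\p_YA_\al)(0)X=R(X,Y)\p_\al v .
\end{gathered}
\end{equation}
Here $\p_X$ is the derivative in $Z$ in the direction $X$. To get the last identity, note that $d_Z\Phi\,A_\al(Z)Y=\na_Y\p_\al\Phi$. Since $\na_X\p_Y\Phi=0$ at $Z=0$, it follows that $(\p_XA_\al)(0)Y=\na_X\na_Y\p_\al\Phi$.

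\smallskip
\noindent{\it Cauchy stability.} Consider a semilinear system of wave equations, possibly coupled with transport equations along a constant null vector, on a truncated backward light cone. Suppose that it has a smooth solution on the whole cone. Then so does every problem whose data and nonlinear terms are close enough in $C^\infty$. The solution depends continuously on these in $C^\infty$, and smoothly on parameters. Signals travel with speed at most one. These facts follow from the usual energy estimates; see \cite[Chapter VI]{Hor2}.

\subsection{Relaxation of the equation}
\begin{lem}\label{lem:rel}
Let $L=\p_t+\theta\cdot\p_x$ with $|\theta|=1$. Let $v:\CC\to N$ be smooth, and let $\om$ be a smooth section of $v^*\Lambda^2TN$ which vanishes near $\{0,T\}\times B$. Assume that
\begin{equation}\label{relax}
 \W(v)=R(\om)Lv\quad\text{in }Q,\qquad \na_L\om=0\quad\text{in }\CC.
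\end{equation}
Then there are smooth solutions $u_j$ of \eqref{WM} with $u_j[0]=v[0]$ on $B$ and $u_j[T]\to v[T]$ in $C^\infty(B)$.
\end{lem}

\begin{proof}
Extend $v$ and its frame to $[0,T]\times\R^d$ as above. Extend $\om(0)$ with compact support, and transport it in parallel along the rays, that is, the integral lines of $L$. This does not change $\om$ in $\CC$. Choose a compact union of rays $K$ which is a neighborhood of $\operatorname{supp}\om$ and misses $\{0,T\}\times B$. Let $F$ be a force with $F(v)=\W(v)-R(\om)Lv$, vanishing over $Q$ and for large $|x|$. Then $V(0)=R(\om)Lv$ in \eqref{PZ}, and every small solution of \eqref{PZ} gives a wave map in $Q$.

\smallskip
{\it Step 1: formal solution.} Put $\phi=t-\theta\cdot x$, so that $\p^\al\phi\,\p_\al=L$ and $L\phi=0$. We look for
\[
 Z\sim\sum_{j\ge1}h^jZ_j(t,x,\vt),\qquad \vt=\phi/h^2,
\]
with profiles $2\pi$-periodic in $\vt$. A prime denotes $\p_\vt$. We write $\bar Z_j=\langle Z_j\rangle$ for the mean in $\vt$, and $Z_j^*=Z_j-\bar Z_j$. On profiles, the left side of \eqref{PZ} is
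\[
 2h^{-2}\big[LZ'+A_L(Z)Z'+\Gamma(Z)(LZ,Z')\big]+\PP(Z),
\]
where $A_L=\p^\al\phi\,A_\al$, and $\PP$ now acts in $(t,x)$ only. Put $\BB(X,Y)=(\p_XA_L)(0)Y$. By \eqref{coef}, the vanishing of the coefficient of $h^j$, $j\ge-1$, reads
\begin{equation}\tag{$E_j$}
 2\na_LZ_{j+2}'+2\sum_{i+k=j+2}\BB(Z_i,Z_k')+\Box Z_j+G_j=0.
\end{equation}
Here $Z_j=0$ for $j\le0$, $G_{-1}=0$ and $G_0=R(\om)Lv$. For $j\ge1$, $G_j$ is a polynomial in $Z_1,\dots,Z_j$ and their first derivatives.

At $t=0$ write $\om=\sum_{i<k}\om^{ik}e_i\wedge e_k$, and set
\[
 Z_1^*=\sum_{i<k}\Big(\frac{\om^{ik}}{m_{ik}}\,e_i\sin m_{ik}\vt+\chi\,e_k\cos m_{ik}\vt\Big).
\]
The $m_{ik}$ are distinct positive integers, and $\chi$ is a cut-off supported in $K\cap\{t=0\}$ which equals $1$ on $\operatorname{supp}\om(0)$. Extend $Z_1^*$ by $\na_LZ_1^*=0$. Then $(E_{-1})$ holds, and $\langle Z_1^*\wedge Z_1'\rangle=-\om$ everywhere. The symmetric part of $\BB$ contributes a $\vt$-derivative to $\BB(Z_1,Z_1')$. Hence, whatever $\bar Z_1$ is, \eqref{coef} gives
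\[
 2\langle\BB(Z_1,Z_1')\rangle=\langle R(Z_1^*,Z_1')\rangle Lv=-R(\om)Lv .
\]
This is the mean of $(E_0)$.

Let $j\ge1$. Suppose that $Z_1,\dots,Z_{j-1}$ and $Z_j^*$ have been found, so that $(E_i)$ holds for $i\le j-2$ and the mean of $(E_{j-1})$ holds. That mean does not involve $\bar Z_j$. The oscillating part of $(E_{j-1})$, integrated in $\vt$, and the mean of $(E_j)$ form the system
\begin{equation}\label{casc}
\begin{split}
 &\na_LZ_{j+1}^*+\BB(\bar Z_j,Z_1^*)=f_j,\\
 &\Box\bar Z_j+2\langle R(Z_{j+1}^*,Z_1')\rangle Lv+l_j(\bar Z_j,\p\bar Z_j)=g_j .
\end{split}
\end{equation}
Here $f_j,g_j$ are known, $\langle f_j\rangle=0$, and $l_j$ is linear with known coefficients. Indeed, terms quadratic in $\bar Z_j$ occur in $(E_j)$ only for $j=1$, and then they are multiplied by $Z_1'$ and have zero mean.

We solve the linear system \eqref{casc} with zero initial data. The energy estimate for $(\bar Z_j,\p_t\bar Z_j,Z^*_{j+1})$ in $H^{m+1}\times H^m\times H^m$ closes for every $m$, so the solution is smooth. It has compact support in $x$. By induction $f_j$ is supported in $K$, and hence so is $Z_{j+1}^*$.

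For a large integer $J$, let $Z^a=\sum_{j\le J}h^jZ_j(t,x,\phi/h^2)$. Then
\begin{equation}\label{resid}
 \sup_{0\le t\le T}\|\PP(Z^a)\|_{H^m}\le C_{J,m}h^{J-1-2m}.
\end{equation}
Since $K$ misses $\{0,T\}\times B$, we have $Z^a[0]=0$ on $B$, and $Z^a[T]\to0$ in $C^\infty(B)$ as $h\to0$.

\smallskip
{\it Step 2: linear stability.} In this step $O(h^k)$ stands for a function $h^kb(t,x,\phi/h^2,h)$, where $b$ is smooth up to $h=0$, periodic in its third variable and compactly supported in $x$. We have
\[
 Z^a=O(h),\qquad \p_\al Z^a=h^{-1}\p_\al\phi\,(Z_1'+O(h))+O(h).
\]
As $\Gamma(0)=0$ and $\p^\al\phi\,\p_\al\phi=0$, the linearization of $\PP$ at $Z^a$ is
\[
 \LL=\Box+2a^*L+(\bar a^\al+O(h))\p_\al+h^{-1}b^*+O(1).
\]
The matrices $\bar a^\al(t,x)$ do not oscillate. The matrices $a^*(t,x,\vt)$ and $b^*=2\BB(\cdot,Z_1')$ have zero mean. Choose a periodic $g$ with $g'=a^*$ and zero mean, and let $G=I-h^2g(t,x,\phi/h^2)$. The term $2\p^\al G\,\p_\al$ cancels $2a^*L$ up to $O(h^2)\p$, and $\Box G=O(1)$. Thus
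\begin{equation}\label{conj}
 G^{-1}\LL G=\Box+(\bar a^\al+O(h))\p_\al+h^{-1}b^*+O(1).
\end{equation}
For an integer $k\ne0$, multiplication by $e^{ik\phi/h^2}$ shifts the spatial frequency $\mu$ to a frequency $\mu'$ with $|\mu-\mu'|=|k|h^{-2}$. We have
\[
 \frac{1+|\mu|}{1+|\mu'|}\le 2|k|h^{-2},\qquad (1+|\mu|)(1+|\mu'|)\ge|k|h^{-2}.
\]
Expanding the coefficients in Fourier series in $\vt$, we see that the multiplications
\[
 O(h):H^{-1/2}\to H^{-1/2},\qquad h^{-1}b^*+O(1):H^{1/2}\to H^{-1/2}
\]
are bounded uniformly in $h$. By Duhamel's formula and Gronwall's inequality, the operator \eqref{conj} satisfies the energy estimate in $H^{1/2}\times H^{-1/2}$ with a constant independent of $h$.

Let $X_m=H^{m+1/2}\times H^{m-1/2}$. The commutator of \eqref{conj} with a spatial derivative of order $m$ maps $X_{m-1}$ to $H^{-1/2}$, with a norm bounded by a power of $h^{-1}$. By induction on $m$,
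\begin{equation}\label{lin}
 \sup_{t\le t_0}\|w[t]\|_{X_m}\le C h^{-k_m}\sup_{t\le t_0}\|\LL w(t)\|_{H^{m-1/2}}
 \quad\text{if } w[0]=0,\ t_0\le T.
\end{equation}
The exponent $k_m$ does not depend on $J$.

\smallskip
{\it Step 3: exact solution.} Fix $m>(d+1)/2$, and solve $\PP(Z^a+w)=0$ with $w[0]=0$. The space $H^{m-1/2}$ is an algebra. So, after increasing $k_m$ independently of $J$, we have for small $\|w[t]\|_{X_m}$
\[
 \|\PP(Z^a+w)-\PP(Z^a)-\LL w\|_{H^{m-1/2}}\le Ch^{-k_m}\|w[t]\|_{X_m}^2 .
\]
By \eqref{resid} and \eqref{lin}, the quantity $E=\sup_{t\le t_0}\|w[t]\|_{X_m}$ satisfies
\[
 E\le Ch^{J-1-2m-k_m}+Ch^{-2k_m}E^2
\]
as long as it is small. Take $J\ge3k_m+2m+3$. For small $h$, a continuity argument shows that $w$ exists on $[0,T]$ and that $E\le h^{2k_m+1}$. It is smooth by persistence of regularity. Thus $\Phi(t,x,Z^a+w)$ solves \eqref{WM} with initial state $v[0]$, and its final state tends to $v[T]$ in $X_m(B)$. Since $m$ is arbitrary, a diagonal sequence has the required properties.
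\end{proof}

\subsection{Reduction to one space dimension}
Let $\rho=T/2>1$, and fix $r\in(1,\rho)$ and $p\in N$. Extend $v_0,v_1$ to $\R^{1+d}$ so that both equal $p$ for $|x|\ge r$. This is possible since $N$ is connected. For $i=0,1$ choose a force $F_i$ with $\W(v_i)=F_i(v_i)$, vanishing over $Q$ and for $|x|\ge r$. Write $x=(x_1,y)$ with $y\in\R^{d-1}$, and let
\[
 \xi=t-x_1-\rho,\qquad \eta=t+x_1+\rho,\qquad\text{so that}\quad \Box=4\p_\xi\p_\eta-\Delta_y .
\]
Then $\xi<0$ on $\{0\}\times B$ and $\xi>0$ on $\{T\}\times B$. Put
\[
 a=2(\rho-r),\qquad \ell=2T+4,\qquad D=\{(\eta,y):\eta\le\ell,\ |y|\le\ell\}.
\]
In $\CC$ we have $\eta\le\ell-1$ and $|y|\le\ell-1$. The traces $c_i(\eta,y)=v_i|_{\xi=0}$ equal $p$ for $\eta\le a$. We regard them as families of curves $\eta\mapsto c_i(\eta,y)$.

Fix a smooth function $\zeta(\eta)$ which is $0$ for $\eta\le0$ and $1$ for $\eta\ge a$. The reduced system, for a map $U(s,\eta,y)$ and a bivector field $\om$ along it, is
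\begin{equation}\label{red}
 \na_sU_\eta=\zeta R(\om)(U_s+U_\eta),\qquad (\na_s+\na_\eta)\om=0.
\end{equation}
The variable $y$ is only a parameter.

\begin{lem}\label{lem:1d}
For all $m\ge1$ and $\delta>0$ there are $S>\ell+2$, a smooth path $\ga:\R\to N$, and a smooth solution $(U,\om)$ of \eqref{red} on $\R\times D$ such that
\begin{enumerate}
\item $U=\ga(s)$ for $\eta\le0$, and $\ga(0)=\ga(S)=p$;
\item $U$ is independent of $s$ on neighborhoods of $(-\infty,0]$ and of $[S,\infty)$, with $U(0)=c_0$ and $\|U(S)-c_1\|_{C^m(D)}<\delta$;
\item $\om$ is supported in $\{1\le s-\eta\le S-\ell-1\}$.
\end{enumerate}
\end{lem}

We postpone the proof to Section \ref{ss:1d} and deduce Theorem \ref{thm:app}.

\smallskip
{\it Step 1: the layer.} Fix a solution as in Lemma \ref{lem:1d}. For small $\e>0$ put
\[
 s=\xi/\e^2,\qquad L_\e=\p_\eta+\e^2\p_\xi+\e\p_{y_1}.
\]
The vector $L_\e$ is null and future directed. Its definition is the point where $d\ge2$ is needed. Let $\chi(s)$ be smooth, with $\chi=1$ for $s\le0$ and $\chi=0$ for $s\ge1$. Consider the system
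\begin{equation}\label{layer}
\begin{split}
 &\W(v)=4\e^{-2}\zeta(\eta)R(\Omega)L_\e v+\chi(s)F_0(v)+(1-\chi(s))F_1(v),\\
 &\na_{L_\e}\Omega=0.
\end{split}
\end{equation}
On $\{s\le0\le\eta\}$ we prescribe $(v,\Omega)=(v_0,0)$. On $\{\eta\le0\le s\}$ we prescribe $v=\ga(s)$, and take $\Omega$ parallel along $L_\e$ with the values $\om(s,0,y)$ at $\eta=0$. Both pairs solve \eqref{layer}; for the second, note that $\zeta=0$ and $x_1\le-\rho$ in its region. Both equal $(p,0)$ near $s=\eta=0$. So they define smooth Cauchy data on the spacelike hyperplane $s+\eta=0$.

For $|y_0|\le\ell-1$ substitute $y=y_0+\e z$. In the variables $(s,\eta,z)$ we have $L_\e=\p_s+\p_\eta+\p_{z_1}$, and the first equation becomes
\[
 4\na_sv_\eta-\sum_i\na_{z_i}v_{z_i}=4\zeta R(\Omega)(v_s+v_\eta+v_{z_1})+\e^2\big(\chi F_0(v)+(1-\chi)F_1(v)\big),
\]
with $F_i$ evaluated at $(\xi,\eta,y)=(\e^2s,\eta,y_0+\e z)$. Work in the fixed backward light cone with vertex $(s,\eta,z)=(S+1,\ell,0)$ and base on $s+\eta=0$. There the equations and the data depend smoothly on $(\e,y_0)$, up to and including $\e=0$. At $\e=0$ the solution is $(U,\om)(s,\eta,y_0)$, which is independent of $z$ and exists in the whole cone.

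By Cauchy stability, the solution exists in the cone for small $\e$, uniformly in $y_0$, and is smooth in $(s,\eta,z,\e,y_0)$. By finite speed of propagation it coincides with the prescribed pairs where $s\le0$ or $\eta\le0$, and the solutions for different $y_0$ agree on overlaps. We thus obtain a smooth solution $(v,\Omega)$ of \eqref{layer} in $\CC\cap\{\xi\le\xi_*\}$, where $\xi_*=\e^2S$. It is also defined near
\[
 \Sigma=\{\xi=\xi_*,\ \eta\le\ell-1,\ |y|\le\ell-1\}.
\]
Setting $z=0$ shows that $v|_\Sigma\to U(S)$ in $C^\infty$ as $\e\to0$. Near $\Sigma$ we have $\chi=0$. We also have $\Omega=0$ there, by Lemma \ref{lem:1d}(3) and $L_\e(s-\eta)=0$. Finally, $v=p$ near $\Sigma\cap\{\eta<0\}$.

\smallskip
{\it Step 2: beyond the layer.} Take a sequence of these solutions with $m\to\infty$ and $\delta\to0$. For each of them choose $\e$ so small that, along the sequence, $\xi_*\to0$ and $(v-v_1)|_\Sigma\to0$ in $C^\infty$. We continue $v$ to $\xi\ge\xi_*$ by Rendall's reduction to a Cauchy problem \cite{Ren}.

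Near $\Sigma$ write $v=\exp_{v_1}(Z^ie_i)$. Then $\PP(Z)=0$, where $\PP$ is the operator \eqref{PZ} for $v_1$ and $F_1$, and $\PP(0)=0$. The form $\Gamma(\p^\al Z,\p_\al Z)$ contains no term quadratic in $\p_\xi Z$. So for $j\ge1$, the equation differentiated $j-1$ times in $\xi$ is a linear ordinary differential equation in $\eta$ for $\p_\xi^jZ|_\Sigma$. Its solution vanishes for $\eta\le0$. Its coefficients and its source are determined by the traces $\p_\xi^iZ|_\Sigma$ with $i<j$, and the source vanishes when these do. By induction,
\[
 \p_\xi^jZ|_\Sigma\to0\quad\text{in }C^\infty\quad\text{for every }j .
\]
Borel's construction gives smooth functions $\tilde Z$ on $\CC$ with the same Taylor series on $\Sigma$ as $Z$, and with $\tilde Z\to0$ in $C^\infty(\CC)$. The function $\PP(\tilde Z)$ vanishes to infinite order on $\Sigma$. Hence $1_{\xi<\xi_*}\PP(\tilde Z)$ is smooth and tends to $0$ in $C^\infty(\CC)$. By Cauchy stability, the problem
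\[
 \PP(\hat Z)=1_{\xi<\xi_*}\PP(\tilde Z),\qquad \hat Z[0]=\tilde Z[0]
\]
eventually has a smooth solution in $\CC$, and $\hat Z\to0$ in $C^\infty(\CC)$. By finite speed of propagation $\hat Z=\tilde Z$ for $\xi\le\xi_*$. Therefore $(v,\Omega)=(\exp_{v_1}(\hat Z^ie_i),0)$, for $\xi\ge\xi_*$, continues our solution of \eqref{layer} smoothly to all of $\CC$.

\smallskip
{\it Step 3: conclusion.} We now have $v[0]=v_0[0]$ on $B$ and $v[T]\to v_1[T]$ in $C^\infty(B)$. The field $\Omega$ is supported in $\{0\le\xi\le\xi_*\}$, which eventually misses $\{0,T\}\times B$. In $Q$ the forces $F_i$ vanish, and $\xi\ge0$ implies $\eta=\xi+2(x_1+\rho)>a$, hence $\zeta=1$. So \eqref{relax} holds, with $L$ a positive multiple of $L_\e$ and $\om$ a constant multiple of $\Omega$. Apply Lemma \ref{lem:rel} to each member of the sequence and take a diagonal sequence. This proves Theorem \ref{thm:app}, given Lemma \ref{lem:1d}.

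\subsection{Control of the reduced system}\label{ss:1d}
We now prove Lemma \ref{lem:1d}. It is convenient to let the field $\om$ travel at a variable speed, and even stop. For a smooth function $\nu(s)\ge0$ and a smooth path $\ga$, consider
\begin{equation}\label{rednu}
\begin{gathered}
 \na_sU_\eta=\zeta R(\om)(U_s+\nu U_\eta),\qquad (\na_s+\nu\na_\eta)\om=0,\\
 U=\ga(s)\quad\text{for }\eta\le0 .
\end{gathered}
\end{equation}
We treat \eqref{rednu} as an evolution in $s$, in the class $U,U_\eta,\om\in C^m(D)$ with $\om$ compactly supported. Since $\na_sU_\eta=\na_\eta U_s$, the first equation is a linear ordinary differential equation in $\eta$ for $U_s$, with $U_s=\dot\ga$ at $\eta=0$. Its solution satisfies $U_s,\p_\eta U_s\in C^m(D)$. The second equation is integrated along the lines $d\eta=\nu\,ds$. No derivative is lost, so Picard iteration gives local existence, uniqueness and persistence of smoothness. A solution on a compact interval persists under small changes of the initial data and of $\nu$, and it depends smoothly on the former and continuously on the latter. Its values for $\eta\le\eta_0$ depend only on the data for $\eta\le\eta_0$.

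If $\om=0$, then $|U_s|=|\dot\ga|$, and $|U_\eta|$ is independent of $s$. By completeness $U$ stays in a compact set, and its higher derivatives satisfy linear inequalities. So the solution exists for every path $\ga$. By uniqueness, if $\ga$ retraces its way then so does $U$.

Let $\MM$ be the Banach manifold of maps $c:D\to N$ with $c,c_\eta\in C^m(D)$ and $c=p$ for $\eta\le a$. Let $\mathcal E$ be the space of $C^m$ functions $f(\eta,y)$ on $\R\times\{|y|\le\ell\}$, with values in $\Lambda^2T_pN$ and support in $\{a\le\eta\le\ell+1\}$.

\smallskip
{\it Step 1: excursions.} Let $\si$ be a smooth path starting at $p$ and constant near its ends. Given $c\in\MM$ and $f\in\mathcal E$, start from
\[
 U=c,\qquad \om=f(\eta+\ell+2,y).
\]
Thus $\om$ is initially supported in $\{\eta\le-1\}$. Run \eqref{rednu} through four stages, with $\nu$ vanishing near the ends of each.
\begin{enumerate}
\item[(i)] Keep $\ga=p$, and let $\int\nu\,ds=\ell+2$.
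\item[(ii)] Keep $\nu=0$, and move $\ga$ along $\si$.
\item[(iii)] Keep $\ga$ at the end of $\si$, and let $\int\nu\,ds=\ell+2$.
\item[(iv)] Keep $\nu=0$, and move $\ga$ back along $\si$.
\end{enumerate}
Stage (i) brings the field $\om$ onto the curves, and after stage (iii) it has left $D$. Throughout, $U=\ga(s)$ for $\eta\le a$. Indeed, in that region $U_s=U_\eta=0$ during (i) and (iii), while $\om=0$ during (ii) and (iv). So the final family of curves belongs to $\MM$. We denote it by $\Psi_\si(c,f)$. The map $\Psi_\si$ is defined and smooth near $\MM\times\{0\}$, and
\[
 \Psi_\si(c,0)=c .
\]
We write $\Psi_p$ when $\si$ is constant.

\smallskip
{\it Step 2: linearization.} Let $c\in\MM$ be smooth. A vector $J\in T_c\MM$ is determined by $P=\na_\eta J$, which may be any $C^m$ section of $c^*TN$ vanishing for $\eta\le a$. By a \emph{Volterra operator} we mean an operator $g\mapsto\int_a^\eta k(\eta,\eta',y)g(\eta',y)\,d\eta'$ with a smooth kernel.

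Let $\bar U$ be the excursion along $\si$ with $f=0$. For fixed $(\eta,y)$, let $\Pi_s$ be the parallel transport from $c(\eta,y)$ along $s\mapsto\bar U(s,\eta,y)$. Identify $T_pN$ with $T_{c(\eta,y)}N$ by parallel transport along $c(\cdot,y)$. Define a linear map $M_\si(\eta,y):\Lambda^2T_pN\to T_{c(\eta,y)}N$ by
\begin{equation}\label{Msig}
 M_\si(\eta,y)\beta=\int_{\text{stage (ii)}}\Pi_s^{-1}R(\Pi_s\beta)\,\bar U_s\,ds .
\end{equation}
We claim that, for some Volterra operator $K_\si$,
\begin{equation}\label{deriv}
 \na_\eta\big(\p_f\Psi_\si(c,0)f-\p_f\Psi_p(c,0)f\big)=M_\si f+K_\si f .
\end{equation}

The first variation $J$ of $U$ and its derivative $P=\na_\eta J$ solve
\begin{equation}\label{jac}
 \na_sP+R(J,\bar U_s)\bar U_\eta=\zeta R(\om)(\bar U_s+\nu\bar U_\eta),
\end{equation}
with zero initial data, where $\om$ is now transported along $\bar U$. Since $J$ is obtained from $P$ by a Volterra operator, the propagator of the homogeneous equation is parallel transport in $s$ plus a Volterra operator. It is the identity across stages (i) and (iii), where $\bar U_s=0$. Its values across (ii) and (iv) are inverse to each other. We consider the source in \eqref{jac} stage by stage.

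The source of stage (i) does not depend on $\si$, and the three later stages together leave its effect unchanged. So it cancels in \eqref{deriv}.

In stage (ii) we have $\nu=0$ and $\om(s,\eta,y)=\Pi_sf(\eta,y)$, and $\zeta=1$ on the support of $f$. This stage contributes $M_\si f$ plus a Volterra term. For the constant path it contributes nothing.

In stage (iii) we have $\bar U_s=0$, and $\om(s,\eta,y)$ is a parallel translate of $f(\eta',y)$. Here $\eta'=\eta-\int\nu\,ds\le\eta$, the integral being taken from the beginning of the stage. Since $\nu\,ds=-d\eta'$, this stage contributes a Volterra term.

In stage (iv) there is no source. This proves \eqref{deriv}.

\smallskip
{\it Step 3: holonomy.} Fix $(\eta_0,y_0)\in D$ with $\eta_0\ge a$, and let $q=c(\eta_0,y_0)$. We show that the ranges of the maps $M_\si(\eta_0,y_0)$ span $T_qN$.

First, the curve $s\mapsto\bar U(s,\eta_0,y_0)$ of stage (ii) can be any smooth path $\lambda$ starting at $q$ and constant near its ends. To see this, solve $\na_\eta U_s=0$ with initial curve $c(\cdot,y_0)$, imposing $U(s,\eta_0)=\lambda(s)$ in place of the condition at $\eta=0$. The solution exists along the whole path, as before. Then take $\si(s)=U(s,0)$.

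Now suppose that $e\in T_qN$ is orthogonal to all the ranges. Then
\[
 \int\big\langle R(\Pi_s\beta)\dot\lambda,\Pi_se\big\rangle\,ds=0
\]
for all $\beta\in\Lambda^2T_qN$ and all such $\lambda$. The integral does not depend on the parametrization, so this holds for every piecewise smooth path from $q$. Append to $\lambda$ a short geodesic segment in an arbitrary direction, and differentiate with respect to its length. As the curvature operators are skew, we find
\[
 \Pi^{-1}R(X,Y)\Pi\,e=0
\]
for the parallel transport $\Pi$ along any path from $q$, and for all vectors $X,Y$ at its end. By the Ambrose--Singer theorem \cite[Chapter II]{KN}, the operators $\Pi^{-1}R(X,Y)\Pi$ span the Lie algebra of the holonomy group at $q$. This group is connected, because $N$ is simply connected. So it fixes $e$, and $e$ extends to a parallel vector field. By \eqref{noflat}, $e=0$.

\smallskip
{\it Step 4: local controllability.} By Step 3 and compactness, there are paths $\si_1,\dots,\si_k$ such that the ranges of $M_{\si_1},\dots,M_{\si_k}$ span the tangent space at every point of $D\cap\{\eta\ge a\}$. Choose linear maps $H_i(\eta,y)$, smooth in $(\eta,y)$, with $\sum_iM_{\si_i}H_i=I$.

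Let $g$ be a $C^m$ section of $c^*TN$ vanishing for $\eta\le a$. Extend $H_ig$ past $\eta=\ell$ to an element $f_i\in\mathcal E$, by a fixed bounded linear extension operator. Let $\Xi(\cdot,g)$ be the composition of the $k$ maps
\[
 c'\mapsto\Psi_{\si_i}\big(\Psi_p(c',-f_i),f_i\big).
\]
Then $\Xi(c',0)=c'$. By \eqref{deriv}, $\na_\eta\,\p_g\Xi(c,0)=I+K$ for a Volterra operator $K$. Its resolvent kernel is smooth, so $I+K$ is invertible on our space of sections. By the implicit function theorem, $c$ has a neighborhood in $\MM$ in which any element can be taken exactly to any other by finitely many excursions.

\smallskip
{\it Step 5: conclusion.} The translates $c_i(\eta-\tau,y)$, $0\le\tau\le\ell$, join $c_0$ and $c_1$ to the constant map $p$. They form a continuous path in $\MM$ from $c_0$ to $c_1$, all of whose points are smooth maps. Cover it by finitely many of the neighborhoods from Step 4. This gives a finite sequence of excursions taking $c_0$ to $c_1$. Replace their functions $f$ by nearby smooth elements of $\mathcal E$. The final family is then within $\delta/2$ of $c_1$ in $C^m(D)$.

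These excursions form a single smooth solution of \eqref{rednu}. Indeed, at the initial time we may place the field for the $j$-th excursion at a distance $(j-1)(2\ell+4)$ to the left of its starting position. Until its turn comes it stays in $\{\eta\le-1\}$, where $\zeta=0$, and so it has no effect on $U$. It reaches its starting position unchanged, because each earlier excursion retraces its path.

Finally replace $\nu$ by $\nu+\nu_0$, with a constant $\nu_0>0$ so small that the final family is within $\delta$ of $c_1$. Use $\int_0^s(\nu+\nu_0)$ as the new variable $s$, and let $S$ be its final value. Then \eqref{rednu} becomes \eqref{red}. The initial field is supported in $\{-(S-\ell-2)\le\eta\le-1\}$, which gives (3). Near $s=0$ and $s=S$ we have $\ga=p$ and $\zeta\om=0$, hence $U_s=0$. So the solution extends to all $s\in\R$ with the properties (1) and (2). This proves Lemma \ref{lem:1d}, and with it Theorem \ref{thm:app}. \qed

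\section{Proof in the exact case: Theorems \ref{thm:ex} and \ref{thm:2d}}
To remove the error left by Theorem \ref{thm:app} we need local exact controllability in the smooth category. In this section $N$ is again an arbitrary complete connected manifold.

\subsection{Local controllability along a solution}
The linear part of the next proof is the compactness and uniqueness argument of \cite{BLR}, combined with the duality method of Lions \cite{Lio}. Smoothness of the solution is obtained by Angenent's parameter trick \cite{Ang}.

\begin{lem}\label{lem:loc}
Let $T>2$ and let $v$ be a smooth solution of \eqref{WM}. Every smooth state close enough to $v[0]$ in $C^\infty(B)$ is joined to $v[T]$ by a smooth solution of \eqref{WM}. If $N$ is a Euclidean space, no closeness is needed.
\end{lem}

\begin{proof}
Extend $v$ as in Section \ref{ss:prel}, and choose a force with $F(v)=\W(v)$ which vanishes over $Q$ and for large $|x|$. Then $Z=0$ solves \eqref{PZ}. Fix an integer $m>d/2$, and let $X=H^{m+1}\times H^m$ on $\R^d$. The solution map $\mathcal S:Z[0]\mapsto Z[T]$ is smooth near $0\in X$. Its derivative $\mathcal U=\mathcal S'(0)$ is the propagator of a system $\Box Z+a^\al\p_\al Z+bZ=0$ with smooth coefficients.

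Fix $r\in(1,T/2)$ and a smooth function $\kappa(x)$ which is $0$ on $B$ and $1$ for $|x|\ge r$. The given state is represented on $B$ by a compactly supported smooth $f$, small in $X$. It suffices to find $g_0,g_1\in H^\infty$, small in $X$, such that
\begin{equation}\label{goal}
 \mathcal S(f+\kappa g_0)+\kappa g_1=0 .
\end{equation}

We claim that the operator $\Lambda(g_0,g_1)=\mathcal U\kappa g_0+\kappa g_1$ maps $X^2$ onto $X$. We have
\[
 \Lambda\big(\mathcal U^{-1}(1-\kappa)g,\,g\big)=g-\mathcal U(1-\kappa)\,\mathcal U^{-1}(1-\kappa)g .
\]
Since $T>2r$, no light ray meets $\{|x|\le r\}$ both at $t=0$ and at $t=T$. By propagation of singularities, $(1-\kappa)\mathcal U^{-1}(1-\kappa)$ is smoothing, and hence compact. So the range of $\Lambda$ is closed.

A functional which annihilates the range corresponds to a distribution solution $q$ of the adjoint system, whose Cauchy data at $t=0$ and at $t=T$ are supported in $\{|x|\le r\}$. Again by propagation of singularities, $q$ is smooth. Take $\beta$ with $4r^2/T^2<\beta<1$, and let
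\[
 \psi=|x|^2-\beta(t-T/2)^2 .
\]
The positive level sets of $\psi$ are noncharacteristic. They are strongly pseudoconvex, because $\psi$ is strictly convex along light rays. We use H\"ormander's uniqueness theorem \cite[Chapter XXVIII]{Hor1} in the following form: {\it if $\psi(X_0)>0$, and near $X_0$ a smooth function $q$ satisfies $|\Box q|\le C(|q|+|\p q|)$ and vanishes where $\psi>\psi(X_0)$, then $q=0$ near $X_0$.} It applies to vector valued $q$, since it rests on a Carleman estimate for $\Box$.

The support of $q$ in $[0,T]\times\R^d$ is compact, and $\psi<0$ on it at $t=0$ and $t=T$. By the theorem, $\psi$ cannot have a positive maximum on this support. So $q[T/2]$ vanishes for $x\ne0$, and therefore $q=0$. This proves the claim.

It follows that $\Lambda\Lambda^*$ is invertible, where $\Lambda^*$ is the Hilbert space adjoint. Substitute $(g_0,g_1)=\Lambda^*g$ in \eqref{goal}, and write the resulting equation as $\Theta(g)=0$. For small $f$, the implicit function theorem gives a small solution $g\in X$ at which $\Theta'(g)$ is invertible. For a Euclidean target the equation is linear, and the same holds for every $f$.

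Let $\tau_b$ be translation by $b\in\R^d$, which is unitary on $X$. The map $\Theta_b=\tau_b\Theta\tau_{-b}$ is obtained from $\Theta$ by translating $f$, $\kappa$ and the coefficients of \eqref{PZ}. All of these are smooth. So $\Theta_b(\cdot)$ is smooth jointly in $b$ and its argument, and $\Lambda_b=\tau_b\Lambda\tau_{-b}$ is smooth in $b$ in the operator norm. Now $\Theta_b(\tau_bg)=0$, and $b\mapsto\tau_bg$ is continuous. By the implicit function theorem it is smooth near $b=0$, with values in $X$. Then so is $\tau_b(g_0,g_1)=\Lambda_b^*\tau_bg$. This means that $g_0,g_1\in H^\infty$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:ex}}
Let $T>4$. By Theorem \ref{thm:app} on $[0,T/2]$, the state $v_0[0]$ can be steered to a smooth state as close to $v_1[T/2]$ as we wish. By Lemma \ref{lem:loc}, applied to $v_1$ on $[T/2,T]$, that state can be steered exactly to $v_1[T]$. The two solutions have the same Cauchy data at $t=T/2$, and the equation determines all higher time derivatives from these data. So together they form a smooth solution in $Q$. \qed

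\subsection{Concluding the proof of Theorem \ref{thm:2d}}
For (1), extend both states smoothly to $\R^2$. By the theorem of Sterbenz--Tataru, we may solve forward from the first state at $t=0$ and backward from the second at $t=T$. Then apply Theorem \ref{thm:ex}.

In (2), a map joining the two states is itself a homotopy. Conversely, if the underlying maps are homotopic, there is a smooth map $H:[0,T]\times\T^2\to N$ with the given states at $t=0$ and $t=T$. Lift it to a map $\tilde H:[0,T]\times\R^2\to\tilde N$ into the universal cover. Regard $K=\T^2\setminus\mathcal O$ as a compact subset of the open square $(-\frac12,\frac12)^2$. It lies in the interior of a closed ball $B_\varrho$ with $\varrho<1/\sqrt2$, so that $T>4\varrho$. As in (1), there is a smooth wave map $w:[0,T]\times B_\varrho\to\tilde N$ with the same states as $\tilde H$ at $t=0$ and $t=T$.

Since $B_\varrho$ is contractible and $\tilde N$ is simply connected, the maps $\tilde H$ and $w$ on $[0,T]\times B_\varrho$ are homotopic relative to $\{0,T\}\times B_\varrho$. We may take the homotopy $G_\tau$ to be smooth, with $G_0=\tilde H$ and $G_1=w$, and to be given near $t=0$ and $t=T$ by interpolation along short geodesics. Then all the $G_\tau$ have the same states at these two times.

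Choose a smooth function $\chi:\R^2\to[0,1]$ which equals $1$ near $K$ and is supported in the interior of both the square and $B_\varrho$. Let $u(t,x)$ be the projection to $N$ of $G_{\chi(x)}(t,x)$ for $x\in\operatorname{supp}\chi$, and let $u=H$ elsewhere. Then $u$ is smooth on $[0,T]\times\T^2$, has the required states at both ends, and satisfies $\W(u)=0$ near $[0,T]\times K$. \qed

\end{document}
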